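\documentclass[11pt, leqno]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\F}{\mathsf{F}}
\newcommand{\J}{\mathsf{J}}
\newcommand{\M}{\mathsf{M}_2}
\newcommand{\eps}{\varepsilon}
\newcommand{\rin}{\rho^{\rm in}}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1}}
\newenvironment{proof}{\par\smallskip\noindent{\sl Proof. \/}}{\unskip\null\hfill$\square$\vskip 0.3cm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Confinement and Rates of Convergence to the Ground State for the Diffusion Dominated Keller-Segel Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
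\maketitle

\begin{abstract}
The Keller-Segel model with porous medium diffusion of exponent $m>2-2/d$ has one stationary state of each mass, up to translation. For general data this state was known to attract the solutions only in the plane, and without a rate. We prove that for every $d\geq3$ and $m>d/2$ the second moment stays bounded, the solution converges to the ground state, and the relative free energy is $O(t^{-2/d})$. No symmetry or smallness is assumed. For $d=2$, $m>1$ and for $d=3$, $m>3/2$, we find the optimal decay exponent under each polynomial moment condition, and we show that the decay is exponential if and only if $e^{a|x|^d}$ is integrable against the initial density for some $a>0$.
\end{abstract}

\section{Introduction}

A free energy with a single critical point is expected to drive its gradient flow to that point. For aggregation-diffusion equations in the whole space this is hard to justify, because the attraction fades with the distance and the mass might split or drift away. The basic example is the Keller-Segel model with degenerate diffusion,
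\begin{equation}\label{KS}
\rho_t=\Delta\rho^m-\nabla\cdot(\rho\nabla u),\qquad u=\K\ast\rho,\qquad\text{in }\R^d,\ d\geq2,
\end{equation}
where $\K$ is the fundamental solution of $-\Delta$. Its free energy is
\[
\G[\rho]=\frac1{m-1}\int\rho^m\,dx-\frac12\int\rho\,\K\ast\rho\,dx .
\]
We always work in the diffusion dominated range $m>2-2/d$, where solutions are global and bounded \cite{CalCar,Sug,BRB,BR}.

The stationary problem is well understood. For $d=2$, Carrillo, Castorina and Volzone \cite{CCV} proved that $\G$ has a unique centered minimizer $\rho_0$ of each mass, that it is the only compactly supported stationary state up to translation, and they proposed it as the long time profile for general data. Carrillo, Hittmeir, Volzone and Yao \cite{CHVY} removed the restriction on the support in all dimensions, and they proved convergence to $\rho_0$ for $d=2$ by compactness. They left two questions open, see also \cite{CCY}: can mass escape to infinity when $d\geq3$, and how fast is the convergence when $d=2$?

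The results we know in this direction need radial symmetry or one space dimension. Kim and Yao \cite{KY} obtained exponential convergence for radial compactly supported data when $d\geq3$, and \cite{CCV} contains a planar version. For other kernels, Shu proved equilibration on the line \cite{Shu1} and tightness of radial solutions in the plane \cite{Shu2}. Recently Deng \cite{Deng} obtained exponential convergence on the line for smooth kernels and $m>2$, using regularity of the free boundary.

This paper treats both questions for arbitrary data
\begin{equation}\label{data}
0\leq\rin\in L^1\cap L^\infty(\R^d),\quad \int\rin=M,\quad\int|x|^2\rin<\infty,\quad\int x\rin=0 .
\end{equation}
Write $\E(t)=\G[\rho(t)]-\G[\rho_0]$. For all $d\geq3$ and $m>d/2$ we show in Theorem \ref{main} that
\[
\sup_{t\geq0}\int|x|^2\rho(t)\,dx<\infty,\qquad\rho(t)\to\rho_0\ \text{ in }L^1\cap L^\infty,\qquad\E(t)\leq Ct^{-2/d}.
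\]
This includes the classical exponents $m=5/3$ and $m=2$ in $\R^3$. For $d=2,3$ and $m>d/2$, which in the plane is the whole range of \cite{CCV}, Theorem \ref{rates} relates the rate to the tail of the datum. A finite moment of order $k\geq2$ gives $\E(t)=O(t^{-k/d})$, with an extra logarithm if $d=2$, and the exponent is optimal. The decay is exponential exactly when $\int e^{a|x|^d}\rin<\infty$ for some $a>0$, in particular for all compactly supported data. For $d\geq3$ and $m=d/2$ we only prove convergence up to translations, and the range $2-2/d<m<d/2$ remains open.

The obstacle to confinement is that the derivative of the second moment has no sign, since a cluster of mass may expand while it relaxes. In Section 2 we subtract the internal variance of all the clusters, and we show that the remainder decreases up to a term linear in the dissipation and a low density pressure. In Section 3 we compare the free energy with the dissipation near $\rho_0$, without any information on the free boundary of the solution. Section 4 combines the two estimates to prove confinement and convergence, and Section 5 contains the sharp rates.

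\section{A corrected second moment}

We first fix the notation. A \emph{density} is a nonnegative uniformly continuous function of mass $M$ with $\M[\rho]:=\int|x|^2\rho<\infty$. We write $\rho(E)=\int_E\rho$ and $\|\cdot\|_*=\|\cdot\|_1+\|\cdot\|_\infty$, so that $\|\nabla\K\ast g\|_\infty\leq C\|g\|_*$. The velocity $v$ and the dissipation are defined by
\[
\rho v=\rho\nabla u-\nabla\rho^m,\qquad\D[\rho]=\int\rho|v|^2\,dx,
\]
with $\D=\infty$ if no such $v\in L^2(\rho)$ exists. If $\D<\infty$, then $\rho^m\in H^1(\R^d)$. Two known results are used throughout.

\begin{itemize}
\item[(F1)] \cite{CalCar,Sug,BRB,BR} For data \eqref{data}, equation \eqref{KS} has a unique weak solution $\rho\in C([0,\infty);L^1)\cap L^\infty(\R^d\times(0,\infty))$. It preserves mass and center of mass, $\M$ is locally bounded in time, and $\G[\rho(t_2)]+\int_{t_1}^{t_2}\D\,dt\leq\G[\rho(t_1)]$ for $t_1<t_2$.
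\item[(F2)] \cite{KZ} If $0\leq w\leq A$ solves $w_t=\Delta w^m-\nabla\cdot(wV)$ weakly in $B_1\times(-1,0]$ and $|V|\leq A$, then $w$ is H\"older continuous in $B_{1/2}\times(-1/4,0]$, with exponent and norm depending only on $d,m,A$.
\end{itemize}
Thus $\rho(t)$ is a density for $t>0$, with a H\"older norm bounded for $t\geq1$. Moreover $\frac{d}{dt}\int\varphi\rho=\int\rho v\cdot\nabla\varphi$ for locally Lipschitz $\varphi$ with $|\nabla\varphi|\leq C(1+|x|)$.

Given $h>0$, set $L_h=(M/h)^{1/d}$ and
\[
\J_h[\rho]=\sup\Big\{\int\phi\rho\,dx-\frac{2h}{d+2}\sum_jr_j^{d+2}\Big\},\qquad\phi(x)=\sup_j\big(r_j^2-|x-c_j|^2\big)_+,
\]
where the first supremum runs over all countable families of balls $B_{r_j}(c_j)$ with $\sum_j r_j^{d+2}<\infty$. The \emph{corrected second moment} is
\[
\F_h[\rho]=\M[\rho]+\J_h[\rho]-\frac d{d+2}ML_h^2 .
\]
The function $|x|^2+\phi$ is convex, and it is affine on each \emph{cell}
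\[
Q_j=\{x:\ \phi(x)=r_j^2-|x-c_j|^2>0\}.
\]
Maximizing over decompositions into clusters is an idea from $N$-body scattering theory, where it goes back to Graf \cite{Graf}.

\begin{theorem}\label{virial}
There are $c,C,\Lambda>0$, depending only on $d$, such that along every solution and for every $h>0$ the function $\F_h[\rho(t)]$ is locally absolutely continuous, and for a.e. $t$
\begin{equation}\label{key}
\frac d{dt}\F_h+c\iint_{|x-y|\geq L_h}\frac{\rho(x)\rho(y)}{|x-y|^{d-2}}\,dx\,dy\leq2d\int\min(\rho,\Lambda h)^m\,dx+\frac Ch\,\D .
\end{equation}
\end{theorem}

We begin with two lemmas on the optimal cells of a fixed density.

\begin{lemma}\label{cells}
The supremum defining $\J_h$ is attained. For an optimal family the cells overlap in null sets, $\rho(Q_j)=hr_j^d$, and $c_j$ is the center of mass of $\rho$ on $Q_j$. Furthermore $\F_h$ is nondecreasing in $h$, and for all $\xi\in\R^d$
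\begin{equation}\label{compare}
\M[\rho]-\int\min(|x-\xi|,L_h)^2\rho\,dx\leq\F_h[\rho]\leq\M[\rho].
\end{equation}
In particular $\F_h\geq0$.
\end{lemma}

\begin{proof}
Since $\int\phi\rho\leq M\sup_j r_j^2$, the sum $\sum_j r_j^{d+2}$ is bounded along a maximizing sequence. After ordering the radii, $r_j\leq Cj^{-1/(d+2)}$. Pass to a diagonal subsequence and discard the balls that shrink to a point or go to infinity. The functions $\phi$ converge pointwise and boundedly, so the limit family is optimal by Fatou's lemma.

No ball is repeated in an optimal family, so the intersection of two cells lies in a hyperplane. Almost every point therefore belongs to at most one cell and to none of the spheres $\partial B_{r_j}(c_j)$. Only finitely many radii exceed any positive number, so we can differentiate under the integral with respect to $r_j$ and $c_j$. This gives the mass and the center of mass of $Q_j$.

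For disjoint sets $E_j$ and points $z_j$, the balls with centers $z_j$ and radii $(\rho(E_j)/h)^{1/d}$ show that
\begin{equation}\label{partition}
\J_h[\rho]\geq\sum_j\Big(\frac d{d+2}h^{-2/d}\rho(E_j)^{1+2/d}-\int_{E_j}|x-z_j|^2\rho\,dx\Big),
\end{equation}
with equality for the optimal cells and their centers. As $\sum_j\rho(E_j)^{1+2/d}\leq M^{1+2/d}$, the right-hand side minus $\frac d{d+2}ML_h^2$ is nonpositive and nondecreasing in $h$. This proves the monotonicity and the upper bound in \eqref{compare}. The single ball $B_{L_h}(\xi)$ gives the lower bound, and $\xi=0$ gives $\F_h\geq0$.
\end{proof}

Define the local radius
\[
r(x)=\max\{r\geq0:\ \rho(B_{2r}(x))\geq hr^d\}\leq L_h .
\]
Then $\rho(B_{2r}(x))\leq hr^d$ for $r\geq r(x)$, with equality at $r=r(x)$, and $r(x)\geq r_j$ on $Q_j$. For small $\delta,\eps>0$ we put
\[
g(x)=\int_{|y-x|\geq\delta r(x)}\frac{\rho(y)}{|x-y|^{d-2}}\,dy,
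\]
and we call $x$ \emph{isolated} if $g(x)<\eps h\,r(x)^2$.

\begin{lemma}\label{isolated}
One can choose $\delta\leq1/32$ and $\eps$, depending only on $d$, so that for every isolated $x$ the ball $B_{r(x)/8}(x)$ is contained in one optimal cell.
\end{lemma}

\begin{proof}
By scaling, let $x=0$ and $h=r(x)=1$. Then $\rho(B_2)=1$ and $\rho(B_L\setminus B_\delta)\leq\eps L^{d-2}$ for all $L$. We take $\eps$ small in terms of $\delta$.

If $Q_j$ meets $B_{1/8}$, then $r_j^d=\rho(Q_j)\leq1+\eps(1+2r_j)^{d-2}$. Hence $r_j\leq2$ and $Q_j\subset B_5$. If also $r_j\geq1/3$, then $|c_j|\leq\delta+3^d5^{d-1}\eps\leq2\delta$.

If $\phi\leq1/4$ on $B_\delta$, adding the ball $B_1$ to the family would gain at least $(1-2^{d-2}\eps)(\frac34-\delta^2)-\frac2{d+2}>0$. So some cell $Q_j$ with $r_j>1/2$ meets $B_\delta$, and $\phi\geq\frac14-(\frac18+2\delta)^2>\frac19$ on $B_{1/8}$. Thus $B_{1/8}$ is covered by cells with radii in $[1/3,2]$ and centers in $\overline B_{2\delta}$.

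Suppose that $Q_i$, $i\neq j$, is one of them. In \eqref{partition} replace $Q_i$ and $Q_j$ by their union, with the point $c_j$. By strict superadditivity the mass terms increase by at least a constant $c_d>0$. The variance terms increase by $\rho(Q_i)|c_i-c_j|^2\leq2^d(4\delta)^2$. For small $\delta$ this contradicts optimality.
\end{proof}

\subsection{Proof of Theorem \ref{virial}}

Only families with $r_j\leq L_h$ matter, and for these $|\nabla\phi|\leq2L_h$. Hence $\J_h[\rho(t)]$ is locally absolutely continuous. Fix a time at which it is differentiable, $\D<\infty$, and which is a Lebesgue point of $t\mapsto(1+|x|)\rho v\in L^1(\R^d)$. At that time $\J_h$ touches from above the function obtained by freezing an optimal family, so the two have the same derivative. Therefore
\begin{equation}\label{deriv}
\frac d{dt}\F_h=2\int\rho v\cdot b\,dx,\qquad b(x)=\begin{cases}c_j&\text{if }x\in Q_j,\\ x&\text{if }\phi(x)=0.\end{cases}
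\end{equation}
Note that $|b(x)-x|\leq r(x)$.

We compare $b$ with the generator of Brock's continuous Steiner symmetrization \cite{Brock}. This symmetrization was introduced into the subject in \cite{CHVY}, and it also underlies the dissipation estimates in \cite{Shu1}. Let $H=\Lambda h$, let $\Sigma=\{(x,z):0<z<\rho(x)\}$ carry the Lebesgue measure, and let $e$ be a unit vector. To $(x,z)\in\Sigma$ we attach a \emph{chord} $I$. If $\rho(x)>H$, it is the component of $\{\rho>\max(z,H)\}\cap(x+\R e)$ that contains $x$. Otherwise $I=\{x\}$. The sets $I\times\{z\}$ partition $\Sigma$.

Let $X$ be the $e$-coordinate of the midpoint of $I$, and let $\ell=\ell(x,e)$ be the length of the longest chord through $x$. It is bounded, because $\{\rho>H\}$ is bounded. With primes referring to a second point of $\Sigma$, and $\langle\cdot\rangle$ denoting the average over $e$, set
\[
\mathcal A_e=\iint_{\Sigma\times\Sigma}\frac{(X-X')^2}{(|x-x'|+|I|+|I'|)^d},\qquad\mathcal A=\langle\mathcal A_e\rangle .
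\]

\step{Step 1. The midpoints attract each other.} We claim that
\begin{equation}\label{s1}
\int_\Sigma X\,v\cdot e\leq\int\min(\rho,H)^m\,dx-c\,\mathcal A_e .
\end{equation}
Consider first the diffusive part of $v$. On $\{\rho>H\}$ it is $-\frac m{m-1}\nabla\rho^{m-1}$. Its $e$-component integrates to zero along almost every chord, since $\rho$ has the same value at both ends. As $X$ is constant on chords, this region contributes nothing. The region $\{\rho\leq H\}$ contributes $-\int(x\cdot e)\,\partial_e\min(\rho,H)^m=\int\min(\rho,H)^m$.

After symmetrization, the attractive part contributes
\[
-\frac1{2|S^{d-1}|}\iint_{\Sigma\times\Sigma}(X-X')\frac{(x-x')\cdot e}{|x-x'|^d}.
\]
Fix two chords on different lines with $X>X'$, and let $x,x'$ be independent and uniformly distributed on them. The law of $\zeta=(x-x')\cdot e$ is symmetric and unimodal about $X-X'$. So on $(0,\infty)$ it dominates the law of $-\zeta$. Since $|x-x'|$ is an even function of $\zeta$, the mean of $\zeta|x-x'|^{-d}$ is at least $(X-X')/\sup_{I\times I'}|x-x'|^d$. This gives \eqref{s1}.

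\step{Step 2. Long chords are rare.} If $\ell\geq4\delta r(x)$, one of the two segments $\{x\pm\tau e:\ell/4<\tau<\ell/2\}$ lies in $\{\rho>H\}$. Writing $g$ in polar coordinates we get
\begin{equation}\label{s2a}
\big\langle\ell^2\,1_{\{\ell\geq4\delta r(x)\}}\big\rangle\leq Cg(x)/H .
\end{equation}
Now let $L=|x-x'|\geq\delta r(x)$. Then $\rho(B_{2L}(x))\leq h(L/\delta)^d$, so the set $\{\rho>H\}\cap B_{2L}(x)$ has volume at most $(L/\delta)^d/\Lambda$. If $\ell(x,e)$ or $\ell(x',e)$ exceeds $L/4$, this set contains a segment of length $L/8$ issuing from $x$ or $x'$ in the direction $\pm e$. Hence this happens for a fraction at most $C\delta^{-d}/\Lambda$ of the directions.

Fix $\Lambda\geq1$ so large that, for a fixed positive fraction of the directions, both lengths are at most $L/4$ and $|(x-x')\cdot e|\geq L/2$. For these directions $|X-X'|\geq L/4$, and the integrand of $\mathcal A_e$ is at least $cL^{2-d}$. Thus
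\begin{equation}\label{s2b}
\mathcal A\geq c\int\rho g\,dx\geq c\iint_{|x-y|\geq L_h}\frac{\rho(x)\rho(y)}{|x-y|^{d-2}}\,dx\,dy .
\end{equation}

\step{Step 3. The midpoints are close to the centers of the cells.} We claim that
\begin{equation}\label{s3}
\Big\langle\int_\Sigma(X-b\cdot e)^2\Big\rangle\leq\frac Ch\,\mathcal A .
\end{equation}
Let $\Sigma_j$ be the set of points of $\Sigma$ whose chord is contained in $Q_j$, and let $\Sigma_*$ be the complement of their union. At a point of $\Sigma_*$, either $x$ is not isolated, and $r(x)^2\leq g(x)/(\eps h)$, or Lemma \ref{isolated} gives $\ell\geq r(x)/8\geq4\delta r(x)$. By \eqref{s2a} and \eqref{s2b},
\begin{equation}\label{irregular}
\Big\langle\int_{\Sigma_*}(\ell+r(x))^2\Big\rangle\leq\frac Ch\int\rho g\,dx\leq\frac Ch\,\mathcal A .
\end{equation}
This settles $\Sigma_*$, because $|X-b\cdot e|\leq\ell+r(x)$.

Let $\nu_j=\rho(Q_j)-|\Sigma_j|$ be the measure of the part of $\Sigma_*$ above $Q_j$, and let $Y=X-c_j\cdot e$. On $\Sigma_j$ we have $|Y|\leq r_j$. Since $\Sigma_j$ is a union of chords and $c_j$ is the center of mass of $Q_j$,
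\[
\Big|\int_{\Sigma_j}Y\Big|=\Big|\int_{\Sigma_j}(x-c_j)\cdot e\Big|\leq r_j\nu_j .
\]
Add $\nu_j\int_{\Sigma_j}Y^2\leq\nu_j|\Sigma_j|r_j^2$ to the identity $|\Sigma_j|\int Y^2=\frac12\iint(X-X')^2+(\int Y)^2$ on $\Sigma_j$, and divide by $\rho(Q_j)=hr_j^d$. We obtain
\[
\int_{\Sigma_j}Y^2\leq\frac1{2hr_j^d}\iint_{\Sigma_j\times\Sigma_j}(X-X')^2+\nu_jr_j^2 .
\]
On $\Sigma_j\times\Sigma_j$ we have $|x-x'|+|I|+|I'|\leq6r_j$, so the first terms sum to at most $C\mathcal A_e/h$. The second terms sum to at most $\int_{\Sigma_*}r(x)^2$, and \eqref{irregular} gives \eqref{s3}.

\step{Step 4. Conclusion.} By \eqref{s1}, \eqref{s3} and the Cauchy-Schwarz inequality,
\[
\int\rho v\cdot b\,dx=d\Big\langle\int_\Sigma(b\cdot e)(v\cdot e)\Big\rangle\leq d\int\min(\rho,H)^m\,dx-c\,\mathcal A+C\sqrt{\D\mathcal A/h}.
\]
Young's inequality, \eqref{deriv} and \eqref{s2b} give \eqref{key}.\hfill$\square$

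\section{Stability of the ground state}

Our next aim is a quantitative form of the uniqueness of stationary states. We recall the qualitative statement. Let $f(s)=(\frac{m-1}ms_+)^{1/(m-1)}$, so that $\rho=f(p)$ for the pressure $p=\frac m{m-1}\rho^{m-1}$.

\begin{itemize}
\item[(F3)] \cite{Lions,LY,KY,CCV,CHVY} Among nonnegative functions of mass $M$ in $L^1\cap L^m$, the functional $\G$ has a minimizer, unique up to translation. The centered one $\rho_0$ is radial and continuous, its support is a ball $\overline B_{R_0}$, and $\rho_0=f(s_0)$, where $s_0=\K\ast\rho_0+c_0$ for a constant $c_0$. Every nonnegative $\rho\in L^1\cap L^\infty$ of mass $M$ with $\rho^m\in H^1_{loc}$ and $\nabla\rho^m=\rho\nabla u$ (and with a finite logarithmic moment if $d=2$) is a translate of $\rho_0$.
\end{itemize}
Notice that $s_0'(r)<0$ for $r>0$. Put $\theta=d(m-1)-(d-2)>0$. The function $\lambda^2\rho_0(\lambda^{2-m}x)$ is stationary, so it is the ground state of mass $\lambda^\theta M$. Hence the minimal energy $\mathsf g(M)$ is smooth in $M$, and
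\begin{equation}\label{scaling}
\mathsf g(M)=\mathsf g(1)M^{1+2(m-1)/\theta}\qquad\text{if }d\geq3 .
\end{equation}
Here $\mathsf g(1)<0$, as one sees by dilating any density. In all dimensions $\mathsf g'(M)=c_0$, because $\mathsf g(\tau M)\leq\G[\tau\rho_0]$ with equality at $\tau=1$.

Let $\E[\rho]=\G[\rho]-\G[\rho_0]$ and $R_1=2R_0$. Let $\omega(x)=\log(2+|x|)$ if $d=2$ and $\omega=1$ if $d\geq3$. Outside $B_{R_1}$ the functions $-s_0$ and $\omega$ are comparable.

\begin{theorem}\label{stab}
There are $\eta,C>0$, depending only on $d,m,M$, such that every density with $\|\rho-\rho_0\|_*\leq\eta$ satisfies
\begin{equation}\label{loj}
\frac1C\int_{|x|>R_1}\omega\rho\,dx\leq\E[\rho]\leq C\,\D[\rho]+C\int_{|x|>R_1}\omega\rho\,dx .
\end{equation}
Moreover, for each $R>R_1$ there are $\eta_R,C_R>0$ such that
\begin{equation}\label{annulus}
\rho(B_R\setminus B_{R_1})\leq C_R\,\D[\rho]\qquad\text{if }\|\rho-\rho_0\|_*\leq\eta_R .
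\end{equation}
\end{theorem}

We first compare $\rho$ with an equilibrium in its own potential. Let $s$ be $u$ plus the constant for which $p-s$ has zero mean on $B_{R_0/2}$. Then $s\to s_0$ in $C^1_{loc}$ as $\|\rho-\rho_0\|_*\to0$. Define the nonnegative functions
\[
\Psi(p,s)=\int_s^p(f(p)-f(q))\,dq=\frac{\rho^m}{m-1}-\rho s+f(s)^m,\qquad\Theta(p,s)=\int_s^pf(q)(q-s)\,dq .
\]
With $\gamma=(m-2)_+/(m-1)<1$, we have on bounded sets of $(p,s)$
\begin{equation}\label{pointwise}
\rho s_-\leq\Psi,\qquad\rho(p-s)^2+|s|^\gamma(\rho-f(s))^2\leq C\Psi .
\end{equation}
The first inequality is clear. On the set $p+|s|=1$, the function $\Psi$ vanishes only at $p=s$, where it is comparable to $(p-s)^2$, and at $(0,-1)$, where the first inequality applies. By homogeneity, $\rho(p-s)^2\leq C(p+|s|)\Psi$ and $(\rho-f(s))^2\leq C(p+|s|)^{(2-m)/(m-1)}\Psi$, and the second inequality follows.

The next lemma is a local substitute, for a nonconvex potential, of the entropy dissipation inequalities in \cite{CJMTU}.

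\begin{lemma}\label{hardy}
For each $R\geq R_1$, if $\|\rho-\rho_0\|_*$ is small enough, then $\int_{B_R}\Psi(p,s)\,dx\leq C_R\,\D[\rho]$.
\end{lemma}

\begin{proof}
Assume $\D<\infty$. On $B_{R_0/2}$ the density is bounded below and $\nabla(p-s)=-v$. By Poincar\'e's inequality, $\int_{B_{R_0/2}}(\Psi+\Theta)\leq C\int_{B_{R_0/2}}(p-s)^2\leq C\D$.

As a function of $(\rho^m,s)$, $\Theta$ is of class $C^1$, with partial derivatives $p-s$ and $f(s)^m-\rho^m$. Hence
\[
\nabla\Theta=\Psi\nabla u-(p-s)\rho v .
\]
Test this identity with $Y=\chi(|x|)\,x/|x|^d$, where $\chi\geq0$ is smooth, supported in $[R_0/4,2R]$, equal to $1$ on $[R_0/2,R]$, and nonincreasing on $[R,2R]$. Then $\nabla\cdot Y\leq0$ outside $B_{R_0/2}$. Also $-\nabla u\cdot Y\geq c|Y|$, since $\nabla u$ is close to $\nabla s_0$. By \eqref{pointwise},
\[
c\int\Psi|Y|\leq\int\Theta\,\nabla\cdot Y-\int(p-s)\rho v\cdot Y\leq C\D+C\Big(\D\int\Psi|Y|\Big)^{1/2},
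\]
and the lemma follows.
\end{proof}

We also need that the only zero modes are the translations. The proof is the classical Sturm argument for radial ground states, as in \cite{Wein}.

\begin{lemma}\label{kernel}
If $\varphi\in H^1_{loc}(\R^d)$ solves $-\Delta\varphi=f'(s_0)\varphi$ and $|\nabla\varphi|=O(|x|^{-d})$ at infinity, then $\varphi=\xi\cdot\nabla s_0$ for some $\xi\in\R^d$.
\end{lemma}

\begin{proof}
The coefficient $f'(s_0)$ is smooth near the origin and integrable in $r=|x|$. Let $y(r)$ be the component of $\varphi$ along a spherical harmonic of degree $k$.

If $k=0$, then $y$ is a multiple of the regular radial solution $y_0=2(m-1)s_0+(2-m)rs_0'$, which comes from the scaling. For $r>R_0$ we have $y_0'=\theta s_0'$, a nonzero multiple of $r^{1-d}$. So $y=0$.

If $k\geq1$, use $z=-s_0'>0$, which solves the equation of degree one. The Wronskian $W=r^{d-1}(y'z-yz')$ tends to zero at $0$ and at $\infty$, and $W'=(k-1)(k+d-1)r^{d-3}yz$. For $k=1$ it follows that $y$ is a multiple of $z$. For $k\geq2$, on a maximal interval $(r_1,r_2)$ where $y>0$ we would have $W(r_1)\geq0\geq W(r_2)$ and $W'>0$, which is impossible. The same applies to $-y$, so $y=0$.
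\end{proof}

\subsection{Proof of Theorem \ref{stab}}

Estimate \eqref{annulus} follows from Lemma \ref{hardy} and \eqref{pointwise}, since $s\leq-c<0$ on $B_R\setminus B_{R_1}$.

\step{Step 1. The lower bound.} Write $\rho=\rho_1+\rho_2$ with $\rho_1=\rho1_{B_{R_1}}$, and let $\mu\leq\eta$ be the mass of $\rho_2$. We have $\K\ast\rho_2\leq C\eta$ and $|\K\ast(\rho_1-\rho_0)|\leq C\eta\omega$. Also $\G[\rho_1]\geq\mathsf g(M-\mu)\geq\mathsf g(M)-c_0\mu-C\mu^2$. Therefore, for small $\eta$,
\[
\E[\rho]\geq\G[\rho_1]-\mathsf g(M)-\int\rho_2\,\K\ast\Big(\rho_1+\frac{\rho_2}2\Big)\geq\int\rho_2\,(-s_0-C\eta\omega)\geq c\int\omega\rho_2 .
\]

\step{Step 2. Estimate of the potential.} The function $\xi\mapsto\int_{B_{R_0}(\xi)}s_0$ has a strict maximum at $0$. So the same function for $s$ has a local maximum at a point which tends to $0$ with $\eta$. We translate $\rho$ to bring this point to the origin, and we define $s$ from the translated density. Then $\psi=s-s_0$ satisfies $\int_{B_{R_0}}\nabla\psi=0$. Let now $\mu=\rho(\{|x|>2R_1\})$. We claim that, for small $\eta$,
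\begin{equation}\label{psi}
\|\psi\|_{H^1(B_{R_1})}\leq C(\sqrt\D+\mu).
\end{equation}

If $\sigma$ is close to $s_0$ in $C^1(\overline B_{2R_1})$, then $\sigma\geq c$ on $B_{R_0/2}$ and $\partial_r\sigma\leq-c$ on the rest of $B_{2R_1}$. So for each $\gamma'\in[0,1)$ the integrals of $|\sigma|^{-\gamma'}$ along rays are uniformly bounded. Estimating the supremum of $\varphi^2$ on each ray, outside $B_{R_0/2}$, by $C\int(\varphi^2+|\varphi\,\partial_r\varphi|)\,dr$, we find
\begin{equation}\label{weight}
\int_B|\sigma|^{-\gamma}\varphi^2\,dx\leq C\|\varphi\|_{L^2(B)}\|\varphi\|_{H^1(B)}\qquad\text{for }B=B_{R_1}\text{ or }B_{2R_1}.
\end{equation}
On $B_{2R_1}$ set $w=\int_0^1f'(s_0+\tau\psi)\,d\tau$ and $\mathsf e=\rho-f(s)$, and extend both by zero. Then $w$ is supported in $B_{R_1}$, and
\[
\rho-\rho_0=w\psi+\mathsf e+\rho1_{\{|x|>2R_1\}} .
\]
Since $f'(\sigma)\leq C|\sigma|^{-\gamma}$, inequality \eqref{weight} also holds with the weight $w$. Lemma \ref{hardy}, \eqref{pointwise} and \eqref{weight} give, for both balls,
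\begin{equation}\label{error}
\int_B|\mathsf e\,\varphi|\,dx\leq C\sqrt\D\,\|\varphi\|_{H^1(B)}.
\end{equation}
Convolution with $\nabla\K$ maps $L^2(B_{R_1})$ to $H^1(B_{2R_1})$, hence also the dual of $H^1(B_{2R_1})$ to $L^2(B_{R_1})$. As $\rho-\rho_0$ has zero mass, we obtain
\begin{equation}\label{linear}
\|\nabla\psi-\nabla\K\ast(w\psi)\|_{L^2(B_{R_1})}+\Big|\int w\psi\,dx\Big|\leq C(\sqrt\D+\mu).
\end{equation}

If \eqref{psi} fails, there are densities $\rho_n\to\rho_0$ with $\sqrt{\D_n}+\mu_n=o(\|\psi_n\|_{H^1})$. Along a subsequence $\varphi_n=\psi_n/\|\psi_n\|_{H^1}$ tends to some $\varphi$, weakly in $H^1(B_{R_1})$ and strongly in $L^2$. By \eqref{weight}, $w_n(\varphi_n-\varphi)\to0$ in the dual of $H^1$. The weights $w_n$ converge to $f'(s_0)$ a.e., and they are bounded in $L^q$ for some $q>1$, so they converge in $L^1$. By Cauchy-Schwarz and \eqref{weight}, $(w_n-f'(s_0))\varphi\to0$ in the dual of $H^1$ if $\varphi$ is bounded, and by density in general.

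Now \eqref{linear} shows that $\varphi_n\to\varphi$ strongly in $H^1(B_{R_1})$, that $\nabla\varphi=\nabla\K\ast(f'(s_0)\varphi)$, and that $\int f'(s_0)\varphi=0$. So $\varphi\neq0$ extends to a function as in Lemma \ref{kernel}, and $\varphi=\xi\cdot\nabla s_0$. But $0=\int_{B_{R_0}}\nabla\varphi=-M\xi/d$, a contradiction.

\step{Step 3. The upper bound.} A direct computation gives
\[
\E[\rho]=\int\Psi(p,s_0)\,dx-\frac12\int(\rho-\rho_0)\,\K\ast(\rho-\rho_0)\,dx,
\]
and the last integral is nonnegative because $\rho-\rho_0$ has zero mass. Since $f^m$ is convex with derivative $f$, on $B_{R_1}$ we have
\[
\Psi(p,s_0)\leq\Psi(p,s)+(\rho-\rho_0)\psi=\Psi(p,s)+w\psi^2+\mathsf e\,\psi .
\]
By Lemma \ref{hardy} and \eqref{psi}--\eqref{error}, the integral of the right-hand side is at most $C(\D+\mu^2)$. Outside $B_{R_1}$ we have $\Psi(p,s_0)\leq C\omega\rho$. Using \eqref{annulus} we conclude that $\E\leq C\D+C\int_{|x|>2R_1}\omega\rho$. Undoing the small translation gives \eqref{loj}.\hfill$\square$

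\section{Confinement of the mass and convergence}

In this section $d\geq3$. From now on $\rho$ is the solution with a datum \eqref{data}, and constants may depend on the datum.

\begin{theorem}\label{main}
Let $d\geq3$ and $m>d/2$. Then $\sup_{t\geq0}\M[\rho(t)]<\infty$, $\|\rho(t)-\rho_0\|_*\to0$ as $t\to\infty$, and $\E(t)\leq Ct^{-2/d}$.
\end{theorem}

The first step is to apply Theorem \ref{virial} at all scales. Put
\[
N(T)=1+\sup_{t\leq T}\M[\rho(t)],\qquad\mathcal D(T)=\int_T^\infty\D\,dt\leq\E(T),
\]
and let $\Pi(r,t)=\iint_{|x-y|\geq r}\rho(x,t)\rho(y,t)\,dx\,dy$. Note that $\mathcal D(T)\to0$.

\begin{lemma}\label{pairs}
Suppose that at each time in $[T,2T]$ the mass outside some ball of radius $R_1$ is at most $\mu$. Let $h$ satisfy $L_h\leq T^{1/d}$, and set
\[
\Gamma=Th^{m-1}(\mu+h)+\mathcal D(T)/h .
\]
Then $\F_h(t)\leq\F_h(T)+C\Gamma$ for $t\in[T,2T]$, and for all $r\geq1$
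\begin{equation}\label{tight}
\frac1T\int_T^{2T}\Pi(r,t)\,dt\leq Cr^{-\theta}(\mu+r^{-d})+CT^{-2/d}\big(\Gamma+N(2T)\big).
\end{equation}
\end{lemma}

\begin{proof}
For all $k>0$ we have $\int\min(\rho,\Lambda k)^m\leq Ck^{m-1}(\mu+k)$. With $k=h$, \eqref{key} gives the first claim. Since $0\leq\F_k\leq\M$, it also gives, for $L\geq L_k$,
\[
\frac1T\int_T^{2T}\big(\Pi(L_k,t)-\Pi(L,t)\big)\,dt\leq CL^{d-2}\Big(k^{m-1}(\mu+k)+\frac{\mathcal D(T)/k+N(T)}T\Big).
\]
Use this with $k=h$, $L=T^{1/d}$, and with $k=2^{jd}h$, $L=2L_k$ for all $j\geq1$ such that $2L_k>r$. Since $L_k^{d-2}k^{m-1}=CL_k^{-\theta}$, all the sums are geometric. Adding $\Pi(T^{1/d},t)\leq CN(2T)T^{-2/d}$ we obtain \eqref{tight}.
\end{proof}

\begin{proposition}\label{orbital}
Let $d\geq3$ and $m\geq d/2$. Then $\E(t)\to0$, and there are points $\xi(t)$ such that $\|\rho(t)-\rho_0(\cdot-\xi(t))\|_*\to0$.
\end{proposition}

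\begin{proof}
Take $h=\eps T^{-2/d}$, so that $Th^{m-1}\leq\eps^{m-1}T^{2/d}$ and $L_h^2=o(T^{2/d})$. Integrating \eqref{key} from a fixed time $T_0$ and using \eqref{compare},
\[
N(2T)\leq N(T_0)+ML_h^2+C\big(\eps^{m-1}+\mathcal D(T_0)/\eps\big)T^{2/d}.
\]
Let $T\to\infty$, then $T_0\to\infty$, then $\eps\to0$. This gives $N(T)=o(T^{2/d})$. In the same way \eqref{tight}, with $\mu=M$, gives
\[
\limsup_{T\to\infty}\frac1T\int_T^{2T}\Pi(r,t)\,dt\leq Cr^{-\theta}\qquad\text{for all }r\geq1 .
\]
Hence there are $t_n\to\infty$ with $\D(t_n)\to0$ and $\sum_{j=0}^n2^{j\theta/2}\Pi(2^j,t_n)\leq C$. By Fubini's theorem there are points $y_n$ such that the mass of $\rho(t_n)$ outside $B_{2^j}(y_n)$ is at most $C2^{-j\theta/2}$ for all $j\leq n$. By (F2), a subsequence of $\rho(\cdot+y_n,t_n)$ converges in $L^1\cap L^\infty$. The limit has mass $M$, and it is stationary because $\|\rho v\|_2^2\leq C\D$. By (F3) it is a translate of $\rho_0$. So $\E(t_n)\to0$, and $\E(t)\to0$ by monotonicity.

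The second claim follows by concentration-compactness \cite{Lions}. Let $t_n\to\infty$ be arbitrary. Since $\G[\rho(t_n)]\to\mathsf g(M)<0$, the norms $\|\rho(t_n)\|_\infty$ are bounded below. So translates of a subsequence converge locally uniformly to some $\bar\rho$ of mass $M'>0$. Cut them along spheres whose radii grow so slowly that the inner parts converge to $\bar\rho$ in $L^1$. The interaction between the inner and outer parts tends to zero, so
\[
\mathsf g(M)\geq\G[\bar\rho]+\mathsf g(M-M')\geq\mathsf g(M')+\mathsf g(M-M').
\]
By \eqref{scaling}, $M'=M$ and $\bar\rho$ is a minimizer. The convergence therefore holds in $L^1$, and in $L^\infty$ by (F2).
\end{proof}

For large $t$, Theorem \ref{stab} now applies to $\rho(\cdot+\xi(t),t)$. In particular the mass outside $B_{R_1}(\xi(t))$ is at most $C\E(t)$. We turn this into a pointwise bound by a doubling argument in the spirit of \cite{PQS}.

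\begin{lemma}\label{sup}
Let $m>d/2$. For each $\eps>0$ there is $R$ such that, for large $t$ and $|x-\xi(t)|\geq R$,
\[
\rho(x,t)^{m-1}\leq\eps|x-\xi(t)|^{2-d}+C\E(t/2)^{2/d}+Ct^{1-m}.
\]
\end{lemma}

\begin{proof}
Let $k_0=\rho(x,t)$ and $r=|x-\xi(t)|$. We may assume $k_0\geq4/t$ and $k_0^{m-1}\geq\eps r^{2-d}$. Since $m>d/2$, this implies $k_0^{-1/2}=o(r)$ and $r^{1-d}=o(k_0^{m/2})$ as $r\to\infty$.

To a point $(y,\tau)$ with $\rho(y,\tau)=k$ attach the cylinder $B_{2\ell}(y)\times[\tau-1/k,\tau]$, where $\ell=k^{(m-2)/2}\leq Ck^{-1/2}$. Start from $(x,t)$. Whenever the current cylinder contains a point where $\rho>2k$, move to that point. Since $\rho$ is bounded, we stop at a point $(y,\tau)$ with $k\geq k_0$ and $\rho\leq2k$ in its cylinder. This cylinder lies within distance $Ck_0^{-1/2}$ of $x$, at times $t'\in[t-2/k_0,t]\subset[t/2,t]$.

Testing the equation with $\min(|\cdot-\xi(t)|,|\xi(t')-\xi(t)|)$ shows that
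\[
|\xi(t')-\xi(t)|\leq C+C\int_{t'}^t\sqrt\D\leq C(1+k_0^{-1/2}).
\]
So for large $R$ the cylinder stays at distance at least $r/2$ from $\xi(t')$.

Let $\mu=C\E(t/2)$ bound the mass outside $B_{R_1}(\xi(t'))$ at these times. If $k\ell^d\geq\mu$, then on $B_\ell(y)\times[\tau-1/k,\tau]$
\[
|\nabla u|\leq C(k\ell+\mu\ell^{1-d}+r^{1-d})\leq Ck\ell .
\]
The function $\rho(y+\ell\,\cdot\,,\tau+\cdot/k)/k$ solves the equation in (F2) with the bounded drift $\nabla u/(k\ell)$, and it equals $1$ at the origin. So $B_\ell(y)$ carries a mass at least $ck\ell^d$ at time $\tau$. In either case $k_0^{\theta/2}\leq k^{\theta/2}=k\ell^d\leq C\mu$. The lemma follows because $2(m-1)/\theta\geq2/d$.
\end{proof}

We record one more inequality, valid for all $d\geq2$. Let $\varphi=\varphi(|x-\xi|)$ be convex, Lipschitz, of class $C^{1,1}$, and zero on $B_{2R_1}(\xi)$. If $\rho(B_{R_1}(\xi))\geq M/2$, then
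\begin{equation}\label{convex}
\int\rho v\cdot\nabla\varphi\,dx\leq\int\rho^m\Delta\varphi\,dx-c\int\frac{\varphi'\,\rho}{|x-\xi|^{d-1}}\,dx .
\end{equation}
Indeed, the attractive term symmetrizes to a negative multiple of the integral of $(\nabla\varphi(x)-\nabla\varphi(y))\cdot(x-y)|x-y|^{-d}\geq0$, and we keep only the pairs with $y\in B_{R_1}(\xi)$. Without its last term, \eqref{convex} needs no condition on the mass.

\subsection{Proof of Theorem \ref{main}}

Fix $\beta\in(1/m,2/d)$ and let $\kappa=\min(\beta m-1,\,2/d-\beta)>0$. For large $T$ we use Lemma \ref{pairs} with $h=T^{-\beta}$ and $\mu=C\E(T)$. Then
\begin{equation}\label{Gamma}
\Gamma\leq CT^{1-\beta m}+CT^\beta\E(T)\leq CT^{-\kappa}\big(1+T^{2/d}\E(T)\big).
\end{equation}

\step{Step 1. The free energy is controlled by the second moment.} Put
\[
\eps_T=\E(T/2)+T^{-2/d},\qquad\lambda=\eps_T^{2/d},\qquad r=\eps_T^{-\alpha},\qquad\frac1\alpha=2+\frac{d(d-2)}2 .
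\]
We have $T^{1-m}\leq\lambda$, because $m-1>4/d^2$. The number $1/\alpha$ is smaller than $\theta+d$, and larger than both $d(d-2)/2$ and $4(d-1)/d$. Hence, as $T\to\infty$,
\begin{equation}\label{exponents}
r\to\infty,\qquad r^{-\theta-d}=o(\eps_T),\qquad r^{d-2}\lambda\to0,\qquad r^{d-1}T^{-1/2}\to0 .
\end{equation}

For $t\in[T,2T]$ apply \eqref{convex} with $\xi=\xi(t)$ and $\varphi'=\min((|x-\xi|-R)_+,1)$, where $R\geq2R_1$ is given by Lemma \ref{sup} for a small fixed $\eps$. The term with $\varphi''$ is controlled by \eqref{annulus}, and we get
\[
c\int\frac{\varphi'\rho}{|x-\xi|^{d-1}}\,dx\leq\sqrt{\mu\D}+C\D+C\lambda\int\frac{\varphi'\rho}{|x-\xi|}\,dx .
\]
By Young's inequality, $C\lambda|x-\xi|^{-1}\leq\frac c2|x-\xi|^{1-d}+C'\lambda^{(d-1)/(d-2)}$. Using \eqref{annulus} again, the mass in $\{R_1\leq|x-\xi|\leq2r\}$ is at most
\[
Cr^{d-1}\big(\sqrt{\mu\D}+\D+\mu\lambda^{(d-1)/(d-2)}\big).
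\]
The average of $\D$ over $[T,2T]$ is at most $\E(T)/T$. By \eqref{exponents}, the average of the last expression is therefore $o(\eps_T)$.

The mass in $\{|x-\xi|>2r\}$ is at most $2\Pi(r,t)/M$. By \eqref{tight}, \eqref{Gamma} and \eqref{exponents}, the average of this quantity is at most $o(\eps_T)+CT^{-2/d}N(2T)$. Averaging the upper bound in \eqref{loj}, we arrive at
\[
\E(2T)\leq o(1)\,\E(T/2)+CT^{-2/d}N(2T).
\]
Since $N$ is nondecreasing, $Z(T)=T^{2/d}\E(T)/N(T)$ satisfies $Z(2T)\leq\frac12Z(T/2)+C$ for large $T$. So $Z$ is bounded, that is,
\begin{equation}\label{EN}
\E(T)\leq CT^{-2/d}N(T).
\end{equation}

\step{Step 2. The second moment is bounded.} By \eqref{Gamma} and \eqref{EN}, $\Gamma\leq CT^{-\kappa}N(T)$. Let $T_j=2^jT_0$ and $h_j=T_j^{-\beta}$. Passing from $h_j$ to $h_{j+1}$ does not increase $\F_h$. So the first claim of Lemma \ref{pairs} can be summed, and for $t\in[T_j,T_{j+1}]$
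\[
\F_{h_j}(t)\leq N(T_0)+CT_0^{-\kappa}N(t),
\]
with $C$ independent of the large time $T_0$. By \eqref{compare} with $\xi=\xi(t)$,
\[
\M(t)\leq\F_{h_j}(t)+MR_1^2+C\E(T_j)L_{h_j}^2\leq N(T_0)+MR_1^2+CT_0^{-\kappa}N(t).
\]
Choosing $CT_0^{-\kappa}\leq1/2$, we see that $N$ is bounded, and \eqref{EN} gives the rate.

Finally, $\xi(t)$ is now bounded. By the conservation of the center of mass and Cauchy-Schwarz, $M\xi(t)=\int x\,(\rho_0(x-\xi(t))-\rho(x,t))\,dx\to0$. Hence $\|\rho(t)-\rho_0\|_*\to0$.\hfill$\square$

\begin{remark}
{\rm The threshold $d/2$ can be read from \eqref{key}. For a cloud of diameter $L$, the attraction beats the pressure term when $h^{m-1}\ll L^{2-d}$, while a dissipation of order one contributes less than $L^2$ when $h\gg L^{-2}$. These two conditions are compatible exactly when $m>d/2$. We expect convergence for all $m>2-2/d$, but we have not proved it.}
\end{remark}

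\section{Sharp rates in dimensions two and three}

We finish by showing that the rate is decided by the tail of the datum. For $d=2$ and $m>1$, we know from \cite[Section 4]{CHVY} that $\rho(t)\to\rho_0$ in $L^1$ for all data \eqref{data}, hence also uniformly by (F2). Together with Theorem \ref{main}, this shows that whenever $d\geq2$ and $m>d/2$ we can use Theorem \ref{stab} and \eqref{convex} for large $t$, with $\xi=0$.

\begin{theorem}\label{rates}
Let $d=2$ and $m>1$, or $d=3$ and $m>3/2$.
\begin{itemize}
\item[(i)] If $\int|x|^k\rin<\infty$ for some $k\geq2$, then $\sup_{t\geq0}\int|x|^k\rho(t)<\infty$, and for $t\geq2$
\[
\E(t)\leq Ct^{-k/2}\log t\quad(d=2),\qquad\E(t)\leq Ct^{-k/3}\quad(d=3).
\]
\item[(ii)] There are $C,\lambda>0$ with $\E(t)\leq Ce^{-\lambda t}$ if and only if $\int e^{a|x|^d}\rin<\infty$ for some $a>0$. In that case $\lambda$ can be chosen depending only on $d,m,M,a$, and $\|\rho(t)-\rho_0\|_*$ decays exponentially too.
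\end{itemize}
\end{theorem}

The lower bounds express the time that distant mass needs to reach the support of $\rho_0$.

\begin{lemma}\label{lower}
Let $d\geq2$, $m>d/2$ and $j\geq1$. Suppose that $|\nabla u(x,t)|\leq A|x|^{1-j}$ for $|x|\geq R_1$ and $t\geq0$. Then for all large $t'$ and all $t\in[0,t']$,
\[
\int_{|x|^j\geq C(1+t'-t)}\rho(x,t)\,dx\leq C\E(t').
\]
\end{lemma}

\begin{proof}
Regard $\K$ as a function of the radius. Let $L(t)^j=R_1^j+jA(t'-t)$ and $\varphi(x,t)=(\K(1)-\K(|x|/L(t)))_+$. This function is Lipschitz and subharmonic in $x$, and $\varphi_t=AL^{-j}|x||\nabla\varphi|\geq|\nabla u||\nabla\varphi|$. Hence $\int\varphi\rho$ is nondecreasing on $[0,t']$. At time $t'$ it is at most $C\E(t')$ by \eqref{loj}, while $\varphi\geq c$ for $|x|\geq2L(t)$.
\end{proof}

\subsection{Proof of Theorem \ref{rates}}

Differential inequalities are meant in integrated form. For the weights $\varphi$ below, we first apply \eqref{convex} to the truncations defined by $\varphi_n'=\min(\varphi',n)$ and then use monotone convergence. The stated upper bounds on $\Delta\varphi$ and $|x|\varphi'$ hold for $\varphi_n$, uniformly in $n$.

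\step{Step 1. Polynomial moments.} For each $\eps>0$ there is $R\geq2R_1$ such that, for large $t$,
\begin{equation}\label{pressure}
\rho^{m-1}\leq\eps|x|^{2-d}+Ct^{-4/3}|x|^2\qquad\text{for }|x|\geq R .
\end{equation}
For $d=2$ this follows from uniform convergence. For $d=3$, Lemma \ref{sup} and Theorem \ref{main} give $\rho^{m-1}\leq\frac\eps2|x|^{-1}+Ct^{-4/9}$, and we apply Young's inequality to $t^{-4/9}=(|x|^{-1})^{2/3}(t^{-4/3}|x|^2)^{1/3}$.

Let $\varphi=(|x|-R)_+^k$. Since $\Delta\varphi\leq C(1+\varphi)$, the moment $\int\varphi\rho$ is locally bounded in time. For $|x|\geq2R$ we have $\Delta\varphi\leq C_k\varphi'/|x|$ and $|x|\varphi'\leq C_k\varphi$. Choose $\eps$ small, and use \eqref{annulus} for $|x|\leq2R$. Then \eqref{convex} and \eqref{pressure} give, for large $t$,
\begin{equation}\label{moment}
\frac d{dt}\int\varphi\rho\,dx+c\int\frac{\varphi'\rho}{|x|^{d-1}}\,dx\leq C\D+Ct^{-4/3}\int\varphi\rho\,dx .
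\end{equation}
Both $\D$ and $t^{-4/3}$ are integrable at infinity, so the moment of order $k$ is bounded.

\step{Step 2. Algebraic decay.} Put
\[
P=\D+\int_{|x|>R_1}|x|^{2-d}\rho\,dx,\qquad Y=e^{At^{-1/3}}\Big(\int(|x|-R)_+^2\rho\,dx+A\E\Big).
\]
For a large constant $A$, inequality \eqref{moment} with exponent $2$, (F1) and \eqref{annulus} give $Y'\leq-cP$ for large $t$. So $Y$ is bounded, and $Y\leq C\D+C\int_{|x|>R_1}|x|^2\rho$ by \eqref{loj}. H\"older's inequality and Step 1 yield $Y\leq CP^{(k-2)/(k-2+d)}$. It follows that $Y(t)\leq Ct^{-(k-2)/d}$.

Hence each interval $[T,2T]$ contains a time at which $P\leq CT^{-(k-2+d)/d}$. At that time we split the integral in \eqref{loj} at $|x|=T^{1/d}$, and we find
\[
\E(2T)\leq C\omega(T^{1/d})\big(T^{(d-2)/d}P+T^{-k/d}\big)\leq C\omega(T^{1/d})\,T^{-k/d}.
\]
This proves (i).

\step{Step 3. Exponential decay.} Assume $\int e^{a|x|^d}\rin<\infty$. By (i), all polynomial moments are bounded in time. Apply (F2) at the length scale $\sqrt\tau$, where $\tau=\min(t,1)$. For some fixed $q>1$, every $n$, and $|x|\geq R_1$, we get
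\[
\rho(x,t)^q\leq C\tau^{-d/2}\int_{B_1(x)}\rho(y,t)\,dy\leq C_n\tau^{-d/2}|x|^{-n}.
\]
Raise this inequality to a small power, take $n$ large, and use that $\rho$ is bounded. This gives
\begin{equation}\label{decay}
\rho^{m-1}\leq C\tau^{-1/2}|x|^{1-2d}\qquad\text{for }|x|\geq R_1 .
\end{equation}

Let $\varphi=\exp\big(a(|x|-2R_1)_+^d\big)-1$. Since $\Delta\varphi\leq C|x|^{2d-2}(1+\varphi)$, estimate \eqref{decay} and Gronwall's lemma show that $\int\varphi\rho$ is locally bounded in time. By \eqref{decay} and uniform convergence, $|x|^{2d-2}\rho^{m-1}\to0$ uniformly for $|x|\geq R_1$. Moreover $\Delta\varphi\leq C|x|^{d-1}\varphi'$ for $|x|\geq4R_1$. Thus \eqref{moment} holds for large $t$ without its last term, and with constants depending only on $d,m,M,a$.

For $|x|\geq4R_1$ we have $\varphi+\omega\leq C\varphi'|x|^{1-d}$. By Theorem \ref{stab}, for a large constant $A$ the function $Y=\int\varphi\rho+A\E$ therefore satisfies $Y'\leq-\lambda Y$ for large $t$. Hence $\E(t)\leq Ce^{-\lambda t}$.

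For every $1$-Lipschitz function $\chi$ with compact support it follows that
\[
\Big|\int\chi\,(\rho(t)-\rho_0)\,dx\Big|\leq\int_t^\infty\sqrt{M\D}\leq Ce^{-\lambda t/2}.
\]
Take $\chi=(\ell-|\cdot-y|)_+$, and let $\alpha$ be the exponent of the uniform H\"older bound. We obtain $\|\rho(t)-\rho_0\|_\infty\leq C\ell^\alpha+C\ell^{-d-1}e^{-\lambda t/2}$ for all $\ell>0$, which gives exponential decay in $L^\infty$. Since the masses agree, $\|\rho(t)-\rho_0\|_1\leq2|B_{R_0}|\,\|\rho(t)-\rho_0\|_\infty$.

\step{Step 4. Necessity.} Assume $\E(t)\leq Ce^{-\lambda t}$. As $\nabla u$ is bounded, Lemma \ref{lower} applies with $j=1$. It shows that the mass outside $B_r$ is at most $Ce^{-cr}$, uniformly in time. Since $\rho$ is bounded,
\[
|\nabla u(x,t)|\leq C|x|^{1-d}+C\Big(\int_{|y|\geq|x|/2}\rho(y,t)\,dy\Big)^{1/d}\leq C|x|^{1-d}.
\]
Now Lemma \ref{lower} with $j=d$ and $t=0$ gives $\int_{|x|\geq r}\rin\leq Ce^{-cr^d}$. So $\int e^{a|x|^d}\rin<\infty$ for $a<c$.\hfill$\square$

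\begin{remark}[Optimality of the exponents]
{\rm For radial data the solution is radial, so $|\nabla u|\leq C|x|^{1-d}$ by Newton's theorem, and Lemma \ref{lower} gives $\E(t)\geq c\int_{|x|^d\geq Ct}\rin$ for large $t$. A radial datum equal to $|x|^{-d-k}(\log|x|)^{-2}$ for large $|x|$ has a finite moment of order $k$, and it satisfies $\E(t)\geq ct^{-k/d}(\log t)^{-2}$. Thus neither the exponent $k/d$ in Theorem \ref{rates} nor the exponent $2/d$ in Theorem \ref{main} can be increased.}
\end{remark}

\end{document}
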